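\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\Lo}{\mathsf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\bs}{\mathbf{s}}
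\newcommand{\bt}{\mathbf{t}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\LD}{\langle\!\langle}
\newcommand{\RD}{\rangle\!\rangle}
\newcommand{\pr}{\operatorname{pr}}

\title[Jacobi forms and elliptic fibrations]{Jacobi forms and the Gromov--Witten theory of elliptic fibrations with arbitrary singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milanov and Shen determined the modular groups of the Gromov--Witten invariants of three elliptic orbifold lines. In higher dimensions, the invariants of an elliptic fibration are expected to be coefficients of Jacobi forms. We prove this for every flat elliptic fibration with a rational section and with canonical bundle pulled back from the base. The genus, the base degree, the singular fibers and the Mordell--Weil group are arbitrary. The generating series with insertions from the base are meromorphic quasi-Jacobi forms of the predicted weight and index, and they satisfy the holomorphic anomaly equation. The result applies to every Calabi--Yau threefold with a flat elliptic fibration over a smooth surface.
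\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi:X\to B$ be a flat morphism of smooth complex projective varieties whose fibers are connected curves. Assume that $\omega_{X/B}=\pi^*\kappa$ for a line bundle $\kappa$ on $B$, and that $X$ carries a line bundle $\sigma$ of degree $1$ on the fibers, for example the closure of a rational section. We call $\pi$ an \emph{elliptic fibration}. Its fibers may be reducible and non-reduced, in any codimension.

We write line bundles additively and identify them with their Chern classes. Fix a line bundle $\nu$ of degree $0$ on the fibers such that $\sigma+s_0\nu$ is $\pi$-ample for some real $s_0$. Every $\pi$-ample $L$ of fiber degree $N$ gives one, namely $\nu=L-N\sigma$. Put
\[
\tilde\sigma=\sigma-\tfrac12\pi^*\pi_*(\sigma^2),\qquad
\tilde\nu=\nu-\pi^*\pi_*(\sigma\nu),\qquad
\iota=-\tfrac12\pi_*(\nu^2).
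\]
The class $\iota$ is integral by Grothendieck--Riemann--Roch.

\subsection{Formulation of the main results}
Let $k$ be an effective curve class on $B$. The triple $(g,n,k)$ is \emph{stable} if $k\ne0$ or $2g-2+n>0$. For a stable triple, let $\bar\psi_i$ be the pull-back of the $i$-th cotangent class of $\Mb_{g,n}(B,k)$. For $\alpha_i\in H^*(B)$ define the \emph{relative ancestor series}
\begin{equation}\label{F}
F_{g,k}(\alpha_1z^{a_1},\dots,\alpha_nz^{a_n})=\sum_{\pi_*\beta=k}q^{\tilde\sigma\cdot\beta}\zeta^{\tilde\nu\cdot\beta}
\int_{[\Mb_{g,n}(X,\beta)]^{\rm vir}}\prod_{i=1}^n{\rm ev}_i^*(\pi^*\alpha_i)\,\bar\psi_i^{a_i}.
\end{equation}
The variable $\zeta$ records the degrees on the fiber components and on the Mordell--Weil classes.

By a \emph{meromorphic Jacobi form} we mean a quotient of two weak Jacobi forms for $\operatorname{SL}_2(\Z)$ \cite{EZ}. An identity between a formal series and such forms is understood after clearing denominators. Let $\eta=q^{1/24}\prod(1-q^m)$ and $E_2=1-24\sum mq^m/(1-q^m)$.

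\begin{theorem}\label{t1}
For every elliptic fibration, every stable triple and all insertions $\vec\alpha$, the series \eqref{F} is a finite sum
\[
F_{g,k}(\vec\alpha)=\eta^{-12\,\kappa\cdot k}\sum_{j\ge0}f_j\,E_2^{\,j},
\]
where $f_j$ is a meromorphic Jacobi form of weight $2g-2+6\,\kappa\cdot k-2j$ and index $\iota\cdot k$.
\end{theorem}

The forms $f_j$ are unique, so the derivative in $E_2$ is well defined. Let $\sum_a\phi_a\otimes\phi^a$ be the class of the diagonal of $B$, and put
\[
(\DD F)_{g,k}(\vec\alpha)=\frac12\sum_aF_{g-1,k}(\vec\alpha,\phi_a,\phi^a)+\frac12\sum_a\sum F_{g_1,k_1}(\vec\alpha_1,\phi_a)\,F_{g_2,k_2}(\phi^a,\vec\alpha_2).
\]
The last sum runs over all splittings of $(g,\vec\alpha,k)$ into two stable parts. Koszul signs are understood throughout.

\begin{theorem}\label{t2}
The holomorphic anomaly equation $\partial F/\partial E_2=-\frac1{12}\DD F$ holds.
\end{theorem}

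These statements are weaker than the conjectures in three respects. We do not locate the poles of the $f_j$; poles in $\zeta$ are expected, but we do not exclude poles along fixed values of $q$. We treat one elliptic variable at a time. Finally, the theorems are numerical and the insertions come from $B$.

\subsection{Applications to Calabi--Yau threefolds}
The last restriction costs nothing for a Calabi--Yau threefold. There the series $F_{g,k}=\sum N_{g,\beta}\,q^{\tilde\sigma\cdot\beta}\zeta^{\tilde\nu\cdot\beta}$ without insertions is the usual genus-$g$ potential in base degree $k$.

\begin{corollary}
Let $\pi:X\to B$ be an elliptic fibration with $\dim X=3$ and $K_X=0$, and let $k\neq0$. Then $F_{g,k}$ has the form given in Theorem \ref{t1} with $\kappa=-K_B$, and
\[
-24\,\frac{\partial F_{g,k}}{\partial E_2}=k\cdot(k+K_B)\,F_{g-1,k}+\sum_{\substack{g_1+g_2=g\\k_1+k_2=k,\ k_i\ne0}}(k_1\cdot k_2)\,F_{g_1,k_1}F_{g_2,k_2}.
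\]
\end{corollary}
\begin{proof}
By dimension only divisors $\phi_a$ contribute to $\DD F$, and they are removed by the divisor equation. The only non-zero factor of base degree $0$ is $F_{1,0}(\phi_a)=-\frac1{24}c_2(X)\cdot\pi^*\phi_a=\frac12K_B\cdot\phi_a$.
\end{proof}

\subsection{Earlier work and the method}
Krawitz--Shen \cite{KS}, Milanov--Ruan \cite{MR} and Milanov--Shen \cite{MS} established the quasi-modularity of the elliptic orbifold lines, using semi-simplicity and global mirror symmetry. For elliptic threefolds, Jacobi forms were predicted by Huang--Katz--Klemm \cite{HKK}. The prediction was extended to reducible fibers and to additional sections in \cite{DZ,LLW,Sch,CKS}; see also \cite{PS}. Oberdieck and Pixton \cite{OP1,OP2} gave the mathematical formulation, including the anomaly equation. They proved it for trivial fibrations and, numerically, for the rational elliptic surface and the Schoen threefold. We know of no earlier proof for a general class of fibrations with reducible fibers.

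We realize $X$ as a fixed component of a torus action on a variety $Y$, and separate its contribution by an idempotent of the quantum cohomology of $Y$. The localization formula of Section \ref{s2} follows Givental \cite{G} and Coates--Givental--Tseng \cite{CGT}. Deformation to the normal cone was used as a master space by Fan--Lee \cite{FL} and Iritani \cite{I}. The idea of deducing finite generation from the polynomiality of a larger theory is due to Chang--Guo--Li \cite{CGL} and Guo--Janda--Ruan \cite{GJR}.

Two further ideas are needed for general singular fibers. First, $Y$ is produced by resolution of singularities, and we know almost nothing about its geometry. Lemma \ref{coset} shows that rationality can nevertheless be read off from its general fiber. Second, the mirror map of $X$ is a divisor class, and reducible fibers in codimension one correct it in a way that we cannot compute. We therefore thicken $B$ to a versal base, where such fibers lie in codimension two. The corrections then vanish when the equivariant parameter of the thickening tends to $0$.

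\section{The relative ancestor potential}\label{s2}

\subsection{Givental's action}
Let $V$ be a finite-dimensional super vector space with a non-degenerate pairing. A \emph{theory} $\Omega$ on $V$ is a collection of supersymmetric multilinear forms $\Omega_{g,k}(v_1,\dots,v_n)$ on $V[\![z]\!]$, one for each stable triple. Each form must vanish when an argument is divisible by a high power of $z$.

Let $S\in\operatorname{End}(V)[\![z]\!]$ be \emph{unitary}, that is, $S(-z)^*S(z)=1$. We define $S^\#\Omega$ as a sum over connected graphs whose vertices carry stable triples, weighted by $1/|{\rm Aut}|$. We put $\Omega$ at the vertices, $S(z)v_i$ on the legs, and
\begin{equation}\label{edge}
\frac{1-S(z)S(w)^*}{z+w}\in (V\otimes V)[\![z,w]\!]
\end{equation}
on the edges. The sum is finite, and $(S_1S_2)^\#=S_2^\#S_1^\#$ by Wick's formula.

Similarly, $e^{c\DD}F$ denotes the graph sum with $F$ at the vertices and $c\sum\phi_a\otimes\phi^a$ on the edges. We have $e^{c\DD}e^{c'\DD}=e^{(c+c')\DD}$ and $\partial_c\,e^{c\DD}F=\DD(e^{c\DD}F)$.

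\subsection{The equivariant setting}\label{setting}
Let a torus $\T$ act on a smooth quasi-projective variety $\BB$ with fixed locus $B$. Assume that there is an invariant retraction $\BB\to B$ and that every complete invariant curve lies in $B$. Let $Y$ be a smooth $\T$-variety with an equivariant projective morphism to $\BB$. A curve in $Y$ is \emph{vertical} if it is contracted in $\BB$.

Fix equivariant divisor classes $D_1,\dots,D_r$ on $Y$. Fix also a relatively ample combination $A$ of them whose real coefficients are linearly independent over $\mathbb Q$. Put $Q^\beta=\prod Q_i^{D_i\cdot\beta}$ and say that this monomial has \emph{order} $A\cdot\beta$. For a ring $R$, let $R(\!(Q)\!)$ be the ring of series in the $Q_i^{\pm1}$ with finitely many terms below any given order. With $R=H^*_\T({\rm pt})$ we get two fields
\[
\K=\operatorname{Frac}\big(R(\!(Q)\!)\big)\ \subset\ \LL=(\operatorname{Frac}R)(\!(Q)\!).
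\]
Put $\HH=H^*_\T(Y)\otimes_R\LL=\bigoplus_FH^*(F,\LL)$, where $F$ runs over the components of $Y^\T$. The pairing on $H^*(F)$ is twisted by $1/e(N_F)$. Vectors and operators defined over $\K$ are called \emph{rational}.

Fix an even class $\bs\in H^*_\T(Y)\otimes_RR(\!(Q)\!)$ of positive order. Define a theory on $\HH$ by
\[
\Omega^Y_{g,k}(v_1z^{a_1},\dots,v_nz^{a_n})=\sum_{\beta\mapsto k}\sum_{m\ge0}\frac{Q^\beta}{m!}\int_{[\Mb_{g,n+m}(Y,\beta)]^{\rm vir}}\prod_{i\le n}{\rm ev}_i^*(v_i)\bar\psi_i^{a_i}\prod_{i>n}{\rm ev}_i^*(\bs).
\]
Here $\bar\psi_i$ is pulled back from $\Mb_{g,n}(\BB,k)$, and the integral is defined by localization.

\emph{The theory $\Omega^Y$ is rational.} Indeed, the map to $\Mb_{g,n}(\BB,k)$ is proper. The equivariant Borel--Moore homology of that space is a finitely generated $R$-module, so the integrals have a common denominator independent of $\beta$ and $m$.

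Let $\LD\cdots\RD^Y$ denote the genus-$0$ descendant correlators in vertical classes, with any number of additional insertions of $\bs$. They define a rational quantum product $\star$, and a fundamental solution $\Lo$ given by
\[
(\Lo(z)v,v')=(v,v')+\LD v,v'/(z-\psi)\RD^Y .
\]
Each $Q$-coefficient of $\Lo$ is a rational function of $z$, which we expand at $z=0$. Let $\partial_u$ be the derivative in $\bs$ in the direction $u$, and let $\xi=Q_i\partial/\partial Q_i$. Then
\begin{equation}\label{qde}
z\partial_u\Lo v=\Lo(u\star v),\qquad (z\xi+D_i)\Lo v=\Lo\big((D_i+\xi\bs)\star v\big).
\end{equation}

\subsection{Localization}
Let $\ep(z)\in\HH[\![z]\!]$ be even and of positive order. Consider the Gromov--Witten theory of $Y^\T$ twisted by the inverse Euler class of the normal bundle, with any number of additional insertions $\ep(\psi)$. Let $\Omega'$ be its relative ancestor theory, in which the additional points are forgotten before taking $\bar\psi_i$. Let $\LD\cdots\RD$ be its vertical genus-$0$ correlators, and put
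\[
(S_\ep(z)v,v')=(v,v')+\LD v/(z-\psi),v'\RD .
\]
Both $\Omega'$ and $S_\ep$ are direct sums over $F$.

\begin{proposition}\label{loc}
There are a series $\ep$ and a unitary $H^*(B)$-linear operator $S(z)$, congruent to $1$ modulo positive order, such that
\[
\Omega^Y=S^\#\Omega',\qquad \Lo(z)=S_\ep(z)^*S(-z),\qquad z\Lo(z)1=z+\ep(-z)+O(z^{-1}).
\]
\end{proposition}
\begin{proof}
We apply virtual localization \cite{GP}. A fixed stable map lies over $B$. Each of its components either maps to $Y^\T$ or is \emph{moving}. A moving component is rational and vertical, and has at most two special points.

Call a maximal connected subcurve mapped to $Y^\T$ a \emph{block}. A block is \emph{essential} if it is not contracted by the map to $\Mb_{g,n}(B,k)$. The complement of the essential blocks consists of vertical trees of genus $0$, attached along moving components. There are three kinds.
\begin{itemize}
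\item A \emph{tail} has one attaching point and none of the first $n$ markings.
\item A \emph{leg} has one attaching point and one of these markings.
\item A \emph{bridge} has two attaching points and none of these markings.
\end{itemize}
The smoothing of an attaching node has a non-zero weight $\omega$. Hence the fixed locus, its virtual class and its normal bundle split at this node, which contributes $1/(\omega-\psi)$. Summing over all tails, legs and bridges therefore gives series $\ep(\psi)$, $\mathsf E(\psi)v$ and $\mathsf B(\psi,\psi')$ in the cotangent classes of the blocks. We include in $\ep$ and $\mathsf E$ the markings that lie on the block itself. These series will never be evaluated, so the orbits need not be isolated. They are $H^*(B)$-linear because the trees are vertical.

On a leg, $\bar\psi_i$ equals the class $\bar\psi$ of the attaching point. On a block, $\psi-\bar\psi$ is the boundary divisor where the point lies on a vertical rational bubble carrying only tails. By the splitting axiom, an insertion $f(\psi)$ can thus be replaced by $[S_\ep f]_+(\bar\psi)$, exactly as in the usual ancestor--descendant relation \cite{G}. So $\Omega^Y$ is the graph sum with vertices $\Omega'$, legs $S:=[S_\ep\mathsf E]_+$ and edges $\mathsf B':=[(S_\ep\otimes S_\ep)\mathsf B]_+$.

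It remains to identify $\mathsf B'$. Recall the identity \cite{G}
\begin{equation}\label{two}
\frac{(v,v')}{z+w}+\Big\langle\!\Big\langle\frac v{z-\psi},\frac{v'}{w-\psi}\Big\rangle\!\Big\rangle=\frac{(S_\ep(z)v,S_\ep(w)v')}{z+w}.
\end{equation}
It also holds for $Y$, with $\Lo^*$ in place of $S_\ep$. Taking a residue gives, for any power series $f$,
\begin{equation}\label{res}
(f(-z),v')+\LD f(\psi),v'/(z-\psi)\RD=([S_\ep f]_+(-z),S_\ep(z)v').
\end{equation}
Now localize $(\Lo v,v')$. The marking carrying $v'$ lies either on a block or on a moving component, where $\psi=-\omega$. These two cases give the two terms on the left of \eqref{res}, with $f=\mathsf Ev$. Hence $\Lo(z)=S_\ep(z)^*S(-z)$. The same argument for one-point correlators gives the formula for $z\Lo(z)1$.

Finally, localize the left side of \eqref{two} for $Y$. The two markings either lie on one block or are separated by a bridge. Using \eqref{two} and \eqref{res}, and cancelling the operators $S_\ep$, we obtain
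\[
S(-z)S(-w)^*=1+(z+w)\,\mathsf B'(-z,-w).
\]
Thus $S$ is unitary and $\mathsf B'$ is given by \eqref{edge}.
\end{proof}

\section{Rationality and the anomaly}\label{s3}

In this section we make two more assumptions.
\begin{itemize}
\item[(a)] $X$ is a component of $Y^\T$, and $X\to B$ is an elliptic fibration.
\item[(b)] $\BB=\hat B\times\A^2$, and $Y\to\hat B$ is smooth over a point $b\in B$. The fiber $X_b$ is smooth, and it is the only fixed component of $Y_b$ with odd cohomology.
\end{itemize}
We grade $H^*(X)(\!(z)\!)$ by complex degree, with $\deg z=1$ and with $\LL$ in degree $0$. Write $N_X=\bigoplus N_\omega$ according to weights, and put $e_0=\prod\omega^{\operatorname{rk}N_\omega}$.

\subsection{The leading terms}
The virtual dimension of $\Mb_{g,n}(X,\beta)$ depends only on $(g,n,k)$, because $K_X$ is a pull-back.

\begin{lemma}\label{lead}
There are $t_0,\varpi_Y\in\LL$ and $t\in H^2(X,\LL)$ with the following properties.
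\begin{itemize}
\item[(i)] On $H^*(X)$ the operator $e^{-t_0/z}S_\ep^*$ has only terms of degree $\ge0$. The degree-$0$ part of $e^{-t_0/z}S_\ep^*1$ is $1+t/z$ modulo $H^{\ge4}$.
\item[(ii)] The degree-$0$ part of $S(z)1|_X$ is $\varpi_Y$.
\item[(iii)] Define $\bt$ by $e^{\bt\cdot\beta}=Q^\beta e^{t\cdot\beta}\prod_\omega\omega^{-c_1(N_\omega)\cdot\beta}$. A correlator of $\Omega'$ on $H^*(X)$ vanishes if its insertions have total degree above the virtual dimension. In the virtual dimension it equals
\[
e_0^{g-1}\varpi_Y^{2-2g-n}\sum_{\pi_*\beta=k}e^{\bt\cdot\beta}\int_{[\Mb_{g,n}(X,\beta)]^{\rm vir}}\prod_i{\rm ev}_i^*(v_i)\bar\psi_i^{a_i}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Replace $\ep(z)-z$ on $X$ by $[e^{t_0/z}(\ep(z)-z)]_+$. By the string equation this does not change $\Omega'$, and it multiplies $S_\ep$ by $e^{-t_0/z}$. Choose $t_0$ so that the new series has no term of degree $0$. It is then $\ep_1z+\ep_2$ plus terms of degree $>1$, with $\ep_1\in\LL$ and $\ep_2\in H^2$. Put $\varpi_Y=1-\ep_1$ and $t=\ep_2/\varpi_Y$.

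The twisting class is $e_0^{g-1}\prod\omega^{-c_1(N_\omega)\cdot\beta}$ plus terms of positive degree. Each additional marking raises the virtual dimension by one. So in the extremal degree only this constant and $\ep_1z+\ep_2$ contribute. The dilaton and divisor equations now give (i) and (iii). Part (ii) follows from (i) and the last two formulas of Proposition \ref{loc}.
\end{proof}

We write $F(\bt)$ for the series \eqref{F} with $e^{\bt\cdot\beta}$ in place of $q^{\tilde\sigma\cdot\beta}\zeta^{\tilde\nu\cdot\beta}$. We put $q=e^{\bt\cdot[X_b]}$. By (i), $t$ can be recovered as follows:
\begin{equation}\label{readt}
t=\text{the coefficient of $z^{-1}$ in the $H^2$-component of }\log\big(\Lo(z)v|_X\big).
\end{equation}
Here $v\in\HH[\![z]\!]$ is any even vector congruent to $1$ modulo positive order.

\subsection{The projector}
\begin{lemma}\label{proj}
The projector $\Pi(z)=S(z)^{-1}\pr_XS(z)$ is rational.
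\end{lemma}
\begin{proof}
Let $\bs$ vary formally in all directions. Since $S_\ep$ is block diagonal, $\Pi(-z)=\Lo^{-1}\pr_X\Lo$. So \eqref{qde} gives
\begin{equation}\label{flat}
z\partial_u\Pi(-z)=[\Pi(-z),u\star].
\end{equation}
Thus $\Pi_0=\Pi(0)$ commutes with quantum multiplication, and $\Pi_0=e\star$ for an idempotent $e$.

By \eqref{qde} we also have $S(-z)\,u\star=(z\partial_u+A_u)S(-z)$, where $A_u=(S_\ep^*)^{-1}z\partial_uS_\ep^*$. By Lemma \ref{lead}(i), $A_u$ acts on $H^*(X)$ as a scalar plus terms of positive degree. Setting $z=0$ shows that every $u\star$ has a single eigenvalue on $e\star\HH$. Hence $e$ remains primitive after any extension of scalars.

As an idempotent of a finite-dimensional commutative $\K$-algebra, $e$ is algebraic over $\K$. Let $e'$ be a Galois conjugate. Restriction to $Y_b$ is a homomorphism of vertical quantum rings defined over $\K$. By (b), the restriction of $e$ acts on the odd cohomology of $Y_b$ by an idempotent congruent to the identity, hence by the identity. The same is then true of $e'$. So $e\star e'\neq0$, and $e'=e$ by primitivity. Thus $e$ is rational. Its Taylor coefficients in $\bs$ are rational too, because idempotents lift uniquely.

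Write $\Pi=\sum\Pi_jz^j$. The equation $\Pi^2=\Pi$ expresses the diagonal blocks of $\Pi_{j+1}$, with respect to $\Pi_0$, through $\Pi_0,\dots,\Pi_j$. Equation \eqref{flat} with $u=e$ expresses its off-diagonal blocks through $\partial_e\Pi_j$. The lemma follows by induction.
\end{proof}

\begin{lemma}\label{lef}
An $H^*(B)$-linear endomorphism of $H^*(X)$ lowers the complex degree by at most $1$. Its part of degree $-1$ is a scalar multiple of $\pi^*\pi_*$.
\end{lemma}
\begin{proof}
Let $d=\dim B$. The fibers are connected curves, so the decomposition theorem \cite{dCM} gives an isomorphism of $H^*(B)$-modules
\[
H^*(X)=H^*(B)\oplus M\oplus\sigma H^*(B).
\]
An ample class of $B$ satisfies hard Lefschetz on the three summands, centered in real degrees $d$, $d+1$ and $d+2$. A non-zero map of real degree $j$ from a Lefschetz module centered at $c$ to one centered at $c'$ has $c+j\ge c'$, as one sees on primitive vectors. Hence $j\ge-2$. A map with $j=-2$ goes from the last summand to the first, and is determined by the image of $\sigma$.
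\end{proof}

\subsection{The correlators}
Choose $\xi=Q_i\partial/\partial Q_i$ with $D_i\cdot[X_b]\neq0$, so that $\xi\log q\ne0$.

\begin{proposition}\label{core}
\begin{itemize}
\item[(i)] If $v\in\HH$ is rational, then the $H^0(X)$-component of $S(0)v$ lies in $\varpi_Y\K$.
\item[(ii)] If $c'\in\dfrac{\xi\log\varpi_Y}{\xi\log q}+\varpi_Y^2\K$, then $\varpi_Y^{2-2g}\,(e^{c'\DD}F(\bt))_{g,k}(\vec\alpha)\in\K$ for all $g,k,\vec\alpha$.
\end{itemize}
\end{proposition}
\begin{proof}
Kato's operator
\[
U=\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}
\]
is rational, unitary and $H^*(B)$-linear, and $U\Pi_0=\Pi U$. Put $V=\Pi_0\HH$. Then $SU$ restricts to a unitary isomorphism $G:V[\![z]\!]\to H^*(X)[\![z]\!]$. The restriction of $U^\#\Omega^Y=(SU)^\#\Omega'$ to $V$ is the graph sum $G^\#\Omega'$, which involves only $X$. This graph sum is therefore rational.

Write $G=(1+zG_1+\cdots)G(0)$. By Lemma \ref{lef}, the part of $G_1$ of degree $-1$ is $c\,\pi^*\pi_*$ for some $c\in\LL$. By the same lemma, the edge term \eqref{edge} of $G$ has degree $\ge\dim X-1$. Its part of degree $\dim X-1$ is $-c\,e_0\sum\pi^*\phi_a\otimes\pi^*\phi^a$.

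The vector $\theta_0=\Pi_0U^{-1}1$ is rational, and $G\theta_0=S(z)1|_X$ has degree-$0$ part $\varpi_Y$. Insert the vectors $\alpha_iz^{a_i}\theta_0$, where the $\alpha_iz^{a_i}$ have total degree equal to the virtual dimension. Each edge of a graph raises the sum of the virtual dimensions of the vertices by $\dim X-1$. So by Lemma \ref{lead}(iii) only the lowest terms of the legs and edges contribute, and we get
\begin{equation}\label{top}
e_0^{g-1}\varpi_Y^{2-2g}\,(e^{-c\DD}F(\bt))_{g,k}(\vec\alpha)\in\K .
\end{equation}
For insertions of any other degree the left side is $0$.

We now compute $c$. Let $u=D_i+\xi\bs$, and let $\rho\in\K$ be the eigenvalue of $u\star$ on $V$. The vector $\theta_1=\Pi_0U^{-1}(u-\rho)=\theta_{10}+z\theta_{11}+\cdots$ is rational. The second equation of \eqref{qde} and Lemma \ref{lead} give
\begin{equation}\label{th1}
G\theta_1=-z\,\xi\varpi_Y+\varpi_Y\,\xi\bt+(\text{terms of degree}>1).
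\end{equation}
Multiply $\theta_{10}$ by the class of a point of $B$. The result $\theta'$ is rational, and $G(0)\theta'$ is $\varpi_Y\,\xi\log q$ times the class of a point of $X$. Pairing $\theta'$ with $\theta_0(0)$ shows that $\varpi_Y^2\,\xi\log q\in\K$. Pairing it with $\Pi_0v$ then proves (i).

The coefficient of $z$ in the $H^0$-component of \eqref{th1} gives
\[
c\,\varpi_Y\,\xi\log q+(G(0)\theta_{11})_{H^0}=-\xi\varpi_Y .
\]
By (i) we conclude that $c+c'\in\varpi_Y^2\K$. Part (ii) follows by applying $e^{(c+c')\DD}$ to \eqref{top}, because a graph with $E$ edges has $\sum_v(2-2g_v)=2-2g+2E$.
\end{proof}

\section{The master space}\label{s4}

Until Section \ref{last} we assume that
\begin{equation}\label{window}
\sigma+s_0\nu\ \text{ is $\pi$-ample for some } s_0\in(3/8,1/2).
\end{equation}
Put $P=\sigma$ and $H=3\sigma+\nu$. Then \eqref{window} says that some $\cL=\ell_1H-\ell_2P$ with positive integers $\ell_1,\ell_2$ and $1/3<\ell_2/\ell_1<1$ is $\pi$-ample.

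Let $\M$ be the smooth stack of integral Gorenstein curves of genus one with two smooth points $P$ and $R$, which may coincide. A family of such curves with line bundles $P,H$ of degrees $1,3$ defines a map to $\M$, with $R$ given by $H-2P$.

\subsection{The versal thickening}
\begin{lemma}\label{versal}
The triple $(X,P,H)$ is pulled back from a flat projective family $(\CC,P,H)$ over a quasi-projective variety $\Hi$, with the following properties.
\begin{itemize}
\item[(i)] Both $\Hi$ and $\CC$ are smooth, and $\cL$ is relatively ample on $\CC$.
\item[(ii)] The locus $\Hi^\circ$ of integral fibers has complement of codimension $\ge2$.
\item[(iii)] The map $\Hi^\circ\to\M$ is dominant, with fibers of positive dimension.
\end{itemize}
\end{lemma}
\begin{proof}
Embed $X$ in a product $\PP$ of three projective spaces by $L$, $L+P$ and $L+H$. Here $L$ is so ample that these bundles have no $H^1$ on the fibers of $\pi$. The fibers $X_b$ are local complete intersections with trivial dualizing sheaf. By Koll\'ar's theorem $R^1\pi_*\omega_X=\omega_B$ \cite{Ko}, the sheaf $R^1\pi_*\OO_X$ is invertible. Hence $h^0(\OO_{X_b})=h^1(\OO_{X_b})=1$ for all $b$.

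We claim that $H^1(N_{X_b/\PP})=0$. Consider the sequence
\[
0\to T_X|_{X_b}\to (T_bB\otimes\OO_{X_b})\oplus T_\PP|_{X_b}\to N_{X_b/\PP}\to0,
\]
and note that $H^1(T_\PP|_{X_b})=0$. By duality, a non-zero class would give a function $f$ near $b$ with $f(b)=0$, $df(b)\ne0$ and $\pi^*df\in\mathfrak m_b\Omega_X$. Choose a smooth curve germ through $b$ on which $f$ is a coordinate. By flatness it is dominated by an arc in $X$. On this arc $f$ generates $\mathfrak m_b$, while $df$ vanishes to lower order than $f$. This is a contradiction, and the claim follows.

So the Hilbert scheme of $\PP$ is smooth along the image of $B$. The universal curve is smooth along the image of $X$, because $X$ is smooth. Let $\Hi$ be a small Zariski neighborhood of the image of $B$. Then (i) holds, and all fibers have trivial dualizing sheaf. Every deformation of a smooth fiber with its three line bundles is realized in $\Hi$, and embeddings can be moved by automorphisms of $\PP$. This gives (iii).

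Suppose that the fibers over a divisor $\Sigma\subset\Hi$ are not integral. Over a general small disc $\Delta$ transversal to $\Sigma$ we get a smooth elliptic surface $p:W\to\Delta$ with trivial canonical bundle. Its central fiber is not multiple, since $P$ has degree one. So it contains a $(-2)$-curve $C$, and $C$ deforms along $\Sigma$.

The class $c_1(\OO(C))\in H^1(\Omega_W)\cong H^1(T_W)$ defines a first order deformation $W_\epsilon$ of $W$. The obstruction to extending $p$ is a section of the line bundle $R^1p_*\OO_W$. It vanishes on the punctured disc, so it is zero. The three line bundles and their sections extend, because $H^2(\OO_W)=0$ and the bundles have no $H^1$. Hence $W_\epsilon$ is induced by a first order deformation of $\Delta\to\Hi$. The deformed disc still meets $\Sigma$ transversally, so $C$ extends to $W_\epsilon$. But the obstruction to extending $C$, in $H^1(N_{C/W})=H^1(\omega_C)=\C$, is $C^2=-2$. This contradiction proves (ii).
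\end{proof}

\subsection{The ambient surfaces}
Over $\Hi^\circ$, embed $\CC$ by $H$ in a bundle of planes and blow up the section $P$. We obtain a bundle $p:Z^{\rm st}\to\Hi^\circ$ with fiber $\mathbb F_1$ and with exceptional divisor $E$. The curve $\CC$ is a fiberwise anticanonical divisor $\{s=0\}$, and $E|_\CC=P$. The bundle $\cL=\ell_1H-\ell_2E$ is ample on $\mathbb F_1$. By Lemma \ref{versal}, the normal bundle of $\CC$ extends to a line bundle $N$ on all of $\CC$.

Let $D=\{f=0\}\subset\Hi$ be a general hypersurface of large degree containing $\Hi\setminus\Hi^\circ$. It is reduced and irreducible, it dominates $\M$, and it does not contain the image of $B$. The next lemma extends $Z^{\rm st}$ across the non-integral fibers at the cost of a modification along $D$. It is a form of N\'eron's smoothening process.

\begin{lemma}\label{amb}
There is a variety $Z$, projective over $\Hi$ and equal to $Z^{\rm st}$ off $D$, which contains $\CC$ as a divisor and is smooth along it. Over $\Hi^\circ$ it is obtained from $(Z^{\rm st},\CC,D)$ by a construction that commutes with smooth base change.
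\end{lemma}
\begin{proof}
We also write $\pi$ for the map $\CC\to\Hi$, and we let $j:\Hi^\circ\to\Hi$ be the inclusion. Replace $\cL$ by a large multiple. Then the restriction maps
\[
j_*p_*\cL\to\pi_*\cL,\qquad j_*p_*(\cL-\CC)\to\pi_*(\cL-N)
\]
are surjective over $\Hi^\circ$. So their cokernels are killed by some power $f^m$. Let $J=(s,f^m)$, and consider the coherent sheaf $\cV=j_*p_*(\cL\otimes J^2)$. Let $Z_0$ be the closure of $Z^{\rm st}|_{\Hi\setminus D}$ in $\operatorname{Proj}\operatorname{Sym}\cV$.

Given a local section $\gamma$ of $\pi_*\cL$, lift $f^m\gamma$ to a section $\tilde\gamma$ of $j_*p_*\cL$. Then $f^m\tilde\gamma$ lies in $\cV$ and restricts to $f^{2m}\gamma$. Thus $\cV$ surjects onto $\pi_*(\cL-2mD)$, and $\CC$ embeds in $Z_0$. Let $I$ be its ideal.

Taking normal derivatives gives a map $I/I^2\to\OO_\CC(mD-N)$. It is defined over $\Hi^\circ$, where $s/f^m$ is a normal coordinate on the blow-up of $J$, and it extends to $\CC$ by Hartogs' theorem. The map is surjective. Indeed, for a local section $\gamma$ of $\pi_*(\cL-N)$, any lift of $f^m\gamma$ lies in $\cL\otimes sJ$ and hence in $\cV$. The map is an isomorphism off $D$, so its kernel is killed by some power $f^{m'}$.

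Let $Z$ be the blow-up of $Z_0$ along $(I,f^{m'})$. Locally $I=(u,u_1,u_2,\dots)$ with $f^{m'}u_i\in I^2$. In the chart $\OO_{Z_0}[I/f^{m'}]$, the ideal $I'$ of $\CC$ is generated by $u/f^{m'}$ and the $u_i/f^{m'}$, and the latter lie in $I'^2$. So $I'/I'^2$ is locally cyclic. Since $\CC$ is smooth, $Z$ is smooth along $\CC$.
\end{proof}

\subsection{The variety $Y$}\label{Y}
Let $T=(\C^*)^2$ act on $\A^2$, whose coordinates $t_1,t_2$ have weights $\la_1,\la_2$. Let $\bar E\subset Z$ be the closure of $E$. Blow up $Z\times\A^2$ along $\CC\times\{t_1=0\}$, and then along the preimage of $\bar E\times\{t_2=0\}$. Call the result $Y_0$. Over a neighborhood of $\CC$, and also off $D$, it is given in a $\PP^1\times\PP^1$-bundle over $Z\times\A^2$ by
\begin{equation}\label{eqs}
y_0\,s_\CC=t_1y_1,\qquad y_0'\,s_{\bar E}=t_2\,y_1'.
\end{equation}
The locus $t_1=y_1=y_0'=0$ is a $T$-fixed copy of $\CC$, along which $Y_0$ is smooth. Its normal bundle has Chern roots $\la_1$, $[\CC]-\la_1$ and $\la_2-[\bar E]$.

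Let $\hat B$ be the deformation to the normal cone of the graph $B\subset B\times\Hi$. It is the union of $B\times\Hi\times\C^*$ and a divisor, the normal bundle of $B$. It carries the usual action of $\C^*$, with fixed locus $B$. We call the equivariant parameter of this action $\mu$. The map $\hat B\to\Hi$ is invariant. The pull-back $\hat X$ of $\CC$ is the deformation to the normal cone of $X\subset B\times\CC$, so it is smooth.

Let $Y$ be the functorial resolution \cite{W} of the main component of $Y_0\times_\Hi\hat B$. Put $\T=T\times\C^*$ and $\BB=\hat B\times\A^2$. The resolution is equivariant, and it is an isomorphism near $\hat X$. So $\hat X$ is a component of $Y^T$, and $X$ is a component of $Y^\T$. For general $b\in B$, the fixed components of $Y_b$ are $X_b$, $\mathbb F_1$, $E$ and a point. Thus the assumptions of Sections \ref{setting} and \ref{s3} hold.

The same construction, with the same integers $\ell_1,\ell_2,m,m'$, can be performed over the stack $\M\times[\A^1/\C^*]$, whose second factor classifies the divisor $D$. It gives a smooth universal space $\mathbf Y$. There is an open set $U\subset\hat B$, with complement of codimension $\ge2$, over which $Y$ is the Tor-independent pull-back of $\mathbf Y$. To see this, note the following.
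\begin{itemize}
\item The non-integral fibers have codimension $\ge2$ in $\hat B$. This follows from Lemma \ref{versal}(ii), since the general fiber over the normal bundle of $B$ is smooth.
\item Off $D$, the space \eqref{eqs} is smooth and is flat over the base.
\item At the generic points of the preimage of $D$, the map to $\M\times[\A^1/\C^*]$ is smooth, because $D$ dominates $\M$.
\end{itemize}

We take as the $D_i$ the class $\OO(1)$ from $Z_0$, the closure of $E$, and the exceptional divisor of each blow-up performed. Over $U$ they are pulled back from $\mathbf Y$. We take $A$ to be a generic small perturbation of $\OO(1)$ that is relatively ample. On the surfaces $\mathbb F_1$ over $t_1t_2\neq0$ we then have
\begin{equation}\label{Aray}
A=A_1H-A_2E,\qquad A_2/A_1>1/3 .
\end{equation}
Let $\K_0\subset\LL_0$ be the fields formed with $R=\C[\la_1,\la_2]$.

We will also use \emph{test spaces}. Take a general rational elliptic surface over $\PP^1$ with sections $P,R$ such that $(R-P)^2=-2$ or $-4$. Let $D\subset\PP^1$ be empty. In the first case we also allow $D$ to be a general point. Pull back $\mathbf Y$ to $\PP^1$. The result is smooth by generic smoothness, since the fibers of the surfaces of the first kind dominate $\M$. If the perturbation is chosen small enough at each successive blow-up, then $A$ is relatively ample on the test spaces too. So Section \ref{s3} applies to them, with $\hat B=\PP^1$ and with the fields $\K_0\subset\LL_0$.

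\section{The mirror map and the proof of the theorems}

\subsection{The periods of $\mathbb F_1$}
For a divisor class $C$ put $[C]_j=\prod_{i=1}^j(C+iz)$, with the usual convention for $j<0$. On $\mathbb F_1$ let $C=3H-E$, and consider
\[
\Phi(x,y)=\sum_{m,n\ge0}x^my^n\frac{[C]_{2m+n}}{[H-E]_n^2\,[H]_m\,[E]_{m-n}}
=\varpi\Big(1+\frac{H\log\frac{Q_f}x+(H-E)\log\frac{Q_e}y}{z}+\cdots\Big).
\]
This defines power series $\varpi,Q_f,Q_e$ in $x,y$. Put $q=Q_f^3Q_e^2$ and $\zeta=Q_fQ_e=e^\delta$. Let $\wp$ be the Weierstrass function of the lattice $2\pi i\Z+\Z\log q$, and abbreviate $\wp^{(j)}=\wp^{(j)}(\delta)$.

\begin{lemma}\label{jac}
The meromorphic Jacobi forms of weight $w$ and index $0$ are exactly the elements of $\varpi^w\,\C(x,y)$.
\end{lemma}
\begin{proof}
Put $J=\wp''$, $\alpha=\wp'^2$ and $\beta=\alpha\,(\wp(2\delta)-\wp)$. The functions $U=\wp-\wp(u)$ and $V=\wp-\wp(u-\delta)$ satisfy
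\[
U^2V^2+\alpha(U+V)+\beta=J\,UV .
\]
Indeed, the difference of the two sides has no poles at $u=0,\delta$, and it vanishes at $u=-\delta$. (This is the parametrization of the Somos-4 recurrence \cite{Ho}.) So the elliptic curve is the closure in the toric surface $\mathbb F_1$ of the zero set of
\[
\mathsf f=a_0-a_1U^{-1}-a_2V^{-1}-a_3UV-a_4(UV)^{-1},\qquad (a_0,\dots,a_4)=\tfrac1J(J,\alpha,\alpha,1,\beta).
\]
It meets the toric boundary at $u=-\delta,0,\delta,2\delta$. The residue of $dU\,dV/(UV\mathsf f)$ is $\pm(\wp''/\wp')\,du$. We claim that
\begin{equation}\label{xy}
x=\frac{a_3a_4}{a_0^2}=\frac\beta{J^2},\qquad y=\frac{a_1a_2}{a_0a_4}=\frac{\alpha^2}{\beta J},\qquad\varpi=\frac{\wp''}{\wp'} .
\end{equation}

To prove this, treat $Q_f,Q_e$ as independent variables and take \eqref{xy} as the definition of $x,y,\varpi$. The Fourier expansion of $\wp$ shows that $x/Q_f$, $y/Q_e$ and $\varpi$ are convergent power series in $Q_f,Q_e$ with constant term $1$. Now integrate the residue along closed cycles and along paths joining boundary points. These integrals are integrals of $dU\,dV/(UV\mathsf f)$ over tubes whose boundaries lie in the toric boundary, and the form has no pole along the toric boundary. So they satisfy the GKZ equations of $\mathsf f$. That is, $\varpi$, $\varpi\log Q_f$ and $\varpi\log Q_e$ are annihilated by
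\[
\theta_x(\theta_x-\theta_y)-x(\theta+1)(\theta+2),\qquad\theta_y^2-y(\theta_x-\theta_y)(\theta+1),
\]
where $\theta_x=x\partial_x$, $\theta_y=y\partial_y$ and $\theta=2\theta_x+\theta_y$. The same operators annihilate $x^{H/z}y^{(H-E)/z}\Phi$. A power series solution without constant term is zero, as one sees from its lowest terms. This proves the claim.

By the duplication formula, $x=\frac14-3\wp\wp'^2/\wp''^2$, and $xy=\wp'^4/\wp''^3$. These two monomials generate all Laurent monomials of weight $0$ in $\wp,\wp',\wp''$. The meromorphic Jacobi forms of index $0$ are the homogeneous rational functions of $\wp,\wp',\wp''$ \cite{EZ}, and $\varpi$ has weight $1$. The lemma follows.
\end{proof}

In particular $E_4/\varpi^4$, $E_6/\varpi^6$ and $\eta^{24}/\varpi^{12}$ lie in $\C(x,y)$. Take logarithmic derivatives of the last function and of the $j$-invariant. For any field $\K\supset\C(x,y)$ stable under $\xi$ we get
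\begin{equation}\label{E2}
\xi\log q\in\varpi^{-2}\K,\qquad\xi\log\varpi\in\tfrac1{12}E_2\,\xi\log q+\K .
\end{equation}

\subsection{The mirror map of $X$}
Off $D$, the fiber \eqref{eqs} is a nef hypersurface in a semi-projective toric variety. This toric variety is the product of $\A^1$ with a $\PP^1$-bundle over the blow-up of $\mathbb F_1\times\A^1$ along $E\times0$. Let $p_1,p_2$ be the equivariant classes for which $y_0,y_1,y_0',y_1'$ have classes $p_1+\la_1$, $C+p_1$, $p_2+\la_2$, $E+p_2$. Let $r_1,r_2$ be the monomials in $Q$ of the curve classes dual to $p_1,p_2$. Let $\beta$ be the class on $\mathbb F_1$ with $H\cdot\beta=m$, $(H-E)\cdot\beta=n$ and $p_i\cdot\beta=0$.

By the toric mirror theorem and quantum Lefschetz \cite{CCIT,CG}, the series
\[
I=\sum\frac{Q^\beta\,r_1^{j_1}r_2^{j_2}\ [C+p_1+\la_1]_{C\cdot\beta+j_1}}
{[H-E]_n^2[H]_m\,[p_1+\la_1]_{j_1}[C+p_1]_{C\cdot\beta+j_1}\,[p_2+\la_2]_{j_2}[E+p_2]_{E\cdot\beta+j_2}[-p_2]_{-j_2}}
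\]
lies on the Lagrangian cone of the twisted theory of the toric variety. Explicitly, $I=\Lo^{\rm tw}(z)v(z)$ at some point $\bs$. Here $\bs$ and $v-1$ have positive order, and their coefficients are polynomials in $\la_1,\la_2$, the divisor classes and (for $v$) $z$. We write these divisor classes in terms of the $D_i$. This defines $\bs$ and $v$ on $Y$, on $\mathbf Y$ and on the test spaces, and we use this $\bs$ from now on.

Put $w_i=\la_i+r_i$, and define $x,y\in\K_0$ by
\begin{equation}\label{mono}
x^my^n=Q^\beta(-w_1)^{-C\cdot\beta}(w_2/r_2)^{E\cdot\beta}.
\end{equation}
They have positive order. Through them, $\varpi,q,\zeta$ become elements of $\LL_0$. In the next proposition we omit from $e^{\bt\cdot\beta}$ the factors coming from the weights $\pm\mu$. They depend only on $k$, multiplicatively, and lie in $\K$.

\begin{proposition}\label{mirror}
We have $\varpi_Y\in\varpi\K_0^\times$, and the two meanings of $q$ agree. The coefficients of $t$ are regular at $\mu=0$. There are non-zero $\Gamma_1,\Gamma_2,\Gamma_3\in\LL_0(q^{1/2})$ such that, at $\mu=0$,
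\begin{equation}\label{univ}
e^{\bt\cdot\beta}=q^{\tilde\sigma\cdot\beta}\,\zeta^{\tilde\nu\cdot\beta}\,\Gamma_1^{\kappa\cdot k}\,\Gamma_2^{\iota\cdot k}\,\Gamma_3^{D\cdot k},\qquad k=\pi_*\beta .
\end{equation}
The same formula, with the same $\Gamma_i$, holds for the test spaces.
\end{proposition}
\begin{proof}
\emph{Regularity.} Evaluation at a marking is proper on the spaces of vertical maps. So each $Q$-coefficient of $\Lo(z)1|_X$ is a series in $1/z$ whose coefficients are polynomial in $\la_1,\la_2,\mu$. By localization it is a rational function of $z$. Its poles are at $0$ and at rational multiples of the weights of vertical orbits leaving $X$. These weights are $\pm\la_1$ and $\la_2$, because $\T$ acts trivially on the fibers of $\hat X$ over $B$. Hence the denominator does not involve $\mu$, and expansion at $z=0$ commutes with setting $\mu=0$.

By \eqref{readt}, $t$ is therefore regular at $\mu=0$. Its value there is the restriction of a class $\hat t\in H^2(\hat X,\LL_0)$, defined by \eqref{readt} from the $T$-equivariant series $\Lo(z)1|_{\hat X}$.

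\emph{Universality.} The class $\hat t$ is determined by its restriction over $U$, since the complement has codimension $\ge2$ in $\hat X$. The same holds for the $D_i|_{\hat X}$ and for the normal bundle of $\hat X$. Vertical genus-$0$ invariants commute with Tor-independent base change between smooth total spaces. So at $\mu=0$ the class $\bt$ is pulled back from a divisor class on the universal curve over $\M\times[\A^1/\C^*]$. The test spaces give pull-backs of the same class.

The complement of the divisor $\delta_0=\{P=R\}$ in $\M$ is open in $[\A^3/\C^*]$, by the Weierstrass form. The generic curve over $\M$ has Picard group generated by $P$ and $R$, and all fibers are integral. Hence the Picard group of the universal curve is generated by $P$, $R$, $\kappa$, $\iota=\kappa+\delta_0$ and $D$. This gives \eqref{univ}, with two series yet to be identified in place of $q$ and $\zeta$. The quantities $\varpi_Y$ and $e^{\bt\cdot[X_b]}$ are computed on a single fiber $Y_b$, so they are universal and independent of $\mu$.

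\emph{Identification.} We work on a test space with $D=\emptyset$. It is a fiberwise nef hypersurface in a toric bundle over $\PP^1$. Its vertical invariants with ambient insertions are the twisted invariants of that bundle \cite{KKP}. Modulo the class of a fiber, these are the twisted invariants of one toric fiber. So, modulo that class, $\Lo(z)v|_X$ is obtained from $I$ by setting $p_1=-\la_1$ and $p_2=-E$.

After this substitution only terms with $j_1\ge0$ and $j:=E\cdot\beta+j_2\ge0$ survive, and all terms have degree $\ge0$. In degree $0$ we may replace $[C-\la_1]_i$ by $(-\la_1)^i$ and $[\la_2-E]_i$ by $\la_2^i$. The sums over $j_1$ and $j$ then become binomial series:
\begin{gather*}
\sum_{j_1\ge0}\binom{C/z+C\cdot\beta+j_1}{j_1}\Big(-\frac{r_1}{\la_1}\Big)^{j_1}=\Big(\frac{w_1}{\la_1}\Big)^{-C/z-C\cdot\beta-1},\\
\sum_{j\ge0}\binom{E/z+E\cdot\beta}{j}\Big(\frac{r_2}{\la_2}\Big)^{j}=\Big(\frac{w_2}{\la_2}\Big)^{E/z+E\cdot\beta}.
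\end{gather*}
Hence the degree-$0$ part of $\Lo(z)v|_X$ is
\[
\frac{\la_1}{w_1}\Big(\frac{w_1}{\la_1}\Big)^{-C/z}\Big(\frac{w_2}{\la_2}\Big)^{E/z}\,\Phi(x,y).
\]
Its $H^0$-component and Proposition \ref{core}(i) give $\varpi_Y\in\varpi\K_0^\times$. Its $H^2$-component gives $t$ by \eqref{readt}.

A curve class $\gamma$ in $X$ has $p_1\cdot\gamma=0$ and $p_2\cdot\gamma=-E\cdot\gamma$. The normal weights contribute $(-\la_1)^{-C\cdot\gamma}\la_2^{E\cdot\gamma}$. So, up to factors depending only on the base degree,
\[
e^{\bt\cdot\gamma}=Q_f^{H\cdot\gamma}Q_e^{(H-P)\cdot\gamma}=q^{P\cdot\gamma}\zeta^{(R-P)\cdot\gamma}.
\]
The classes $P$ and $R$ are independent modulo the fiber class on the test surface. This identifies the two series.
\end{proof}

Let $\varphi=\varphi_{-2,1}$ be the standard weak Jacobi form of weight $-2$ and index $1$. Put $\widetilde F=e^{E_2\DD/12}F$.

\begin{lemma}\label{inK}
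The series
\[
\mathcal G=\widetilde F_{g,k}(\vec\alpha)\ \eta^{12\kappa\cdot k}\,\varphi^{-\iota\cdot k}\,\varpi^{-(2g-2+6\kappa\cdot k+2\iota\cdot k)}
\]
lies in $\K_0$.
\end{lemma}
\begin{proof}
By \eqref{E2} and Proposition \ref{mirror}, we may take $c'=E_2/12$ in Proposition \ref{core}. So $\varpi^{2-2g}(e^{E_2\DD/12}F(\bt))_{g,k}(\vec\alpha)$ lies in $\K$, and its coefficients are regular at $\mu=0$. Write it as a quotient of two elements of $R(\!(Q)\!)$. By regularity, any power of $\mu$ dividing the denominator also divides the numerator. We cancel it and set $\mu=0$. This gives
\begin{equation}\label{almost}
\varpi^{2-2g}\,\Gamma_1^{\kappa\cdot k}\Gamma_2^{\iota\cdot k}\Gamma_3^{D\cdot k}\,\widetilde F_{g,k}(\vec\alpha)\in\K_0 .
\end{equation}

The same holds for the test spaces. Take $g=n=0$ and $k=[\PP^1]$ there, so that $\widetilde F=F$, $\kappa\cdot k=1$ and $m:=\iota\cdot k\in\{1,2\}$. Bryan and Leung \cite{BL} proved that, for any section, the genus-$0$ invariants in the classes (section)$\,+\,d\cdot$(fiber) have generating series $\prod_j(1-q^j)^{-12}$. Summing over the Mordell--Weil lattice $E_8$ gives $F_{0,k}=\Theta_m/\eta^{12}$. Here $\Theta_m$ is the theta function of $E_8$ restricted to the line through $R-P$, a non-zero Jacobi form of weight $4$ and index $m$.

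By Lemma \ref{jac}, $\Theta_m\in\varphi^m\varpi^{4+2m}\C(x,y)$. Comparing the three tests shows that
\[
\Gamma_1\varpi^6\eta^{-12},\qquad\Gamma_2\varphi\varpi^2,\qquad\Gamma_3
\]
all lie in $\K_0^\times$. Substituting in \eqref{almost} proves the lemma.
\end{proof}

\subsection{A rationality criterion}
The field $\K_0$ is very large. However, it contains few series in $x$ and $y$ alone.

\begin{lemma}\label{coset}
If a series $\mathcal G=\sum_{m,n\in\Z}\mathcal G_{mn}x^my^n\in\LL_0$ with complex coefficients lies in $\K_0$, then $\mathcal G\in\C(x,y)$.
\end{lemma}
\begin{proof}
The $r_i$ have positive order. So the substitution $\la_i=w_i-r_i$ identifies $\C[\la](\!(Q)\!)$ with $\C[w](\!(Q)\!)$, and $\C(\la)(\!(Q)\!)$ with $\C(w)(\!(Q)\!)$. Write $h\,\mathcal G=h'$ with $h,h'\in\C[w](\!(Q)\!)$ and $h\ne0$. By \eqref{mono}, $x$ and $y$ are, up to sign, monomials in $Q$ and $w$.

Give each monomial in $Q$ a \emph{weight} equal to its order. Give $w_1$ and $w_2$ the weights
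\[
A_1/3\qquad\text{and}\qquad A_2-A_1/3+\operatorname{ord}(r_2).
\]
These are positive by \eqref{Aray}. Therefore $h$ and $h'$ have only finitely many terms of any given weight. On the other hand, \eqref{mono} and \eqref{Aray} show that $x$ and $y$ have weight $0$.

Decompose $h$ and $h'$ according to the cosets of the group of monomials generated by $x$ and $y$. The weight is constant on each coset, so each piece is a finite sum. The equation $h\,\mathcal G=h'$ holds coset by coset. A coset on which $h$ is non-zero expresses $\mathcal G$ as a quotient of two Laurent polynomials in $x,y$.
\end{proof}

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}\label{last}
Assume first that \eqref{window} holds. The series $\mathcal G$ of Lemma \ref{inK} depends only on $q$ and $\zeta$, so it is a series in $x$ and $y$. The exponents are integers, because $\tilde\sigma\cdot\beta\equiv\frac12\kappa\cdot k$ modulo $\Z$. By Lemmas \ref{inK} and \ref{coset}, $\mathcal G\in\C(x,y)$. Lemma \ref{jac} now gives the following statement.
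\begin{itemize}
\item[$(*)$] The series $\eta^{12\kappa\cdot k}\widetilde F_{g,k}(\vec\alpha)$ is a meromorphic Jacobi form of weight $2g-2+6\kappa\cdot k$ and index $\iota\cdot k$.
\end{itemize}

Next we prove $(*)$ for a general pair $(\sigma,\nu)$. Choose integers $m$ and $n>0$ with $(s_0-m)/n\in(3/8,1/2)$. Then the pair $(\sigma+m\nu,\,n\nu)$ satisfies \eqref{window}. Let $\widetilde F'$ be its series, and put $\ell=\iota\cdot k$. From the definitions of $\tilde\sigma$ and $\tilde\nu$ we get
\[
\widetilde F'_{g,k}(q,\zeta)=q^{m^2\ell}\zeta^{2mn\ell}\,\widetilde F_{g,k}(q,q^m\zeta^n).
\]
The elliptic transformation law of $\varphi$ turns this into
\[
\frac{\widetilde F'_{g,k}(q,\zeta)}{\varphi(q,\zeta^n)^\ell}=\Big(\frac{\widetilde F_{g,k}}{\varphi^\ell}\Big)(q,q^m\zeta^n).
\]
By $(*)$ for $\widetilde F'$, the left side times $\eta^{12\kappa\cdot k}$ is a meromorphic Jacobi form of index $0$. It is invariant under $\zeta\mapsto e^{2\pi i/n}\zeta$. By modularity it is then invariant under translation by all $n$-torsion points. So it equals $f(q,\zeta^n)=f(q,q^m\zeta^n)$ for a meromorphic Jacobi form $f$ of index $0$ and the same weight. This proves $(*)$ for $(\sigma,\nu)$.

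Finally, $F=e^{-E_2\DD/12}\widetilde F$. A graph with $j$ edges contributes $E_2^j$ times a product of series $\widetilde F_{g_v,k_v}$, where $\sum(2g_v-2)=2g-2-2j$ and $\sum k_v=k$. Together with $(*)$ this proves Theorem \ref{t1}. Differentiating in $E_2$ gives $\partial F/\partial E_2=-\frac1{12}\DD F$, which is Theorem \ref{t2}.\qed

\end{document}
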